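\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,noend]{algorithm2e}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage{parskip}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\OPT}{\textup{\textsc{Opt}}}
\newcommand{\ALG}{\textup{\textsc{RO-SNDP}}}
\newcommand{\aug}{\mathsf{aug}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sse}{\subseteq}
\newcommand{\sm}{\setminus}

\title{Random-Order Survivable Network Design\\ without Dependence on the Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
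In online survivable network design, we are given an undirected graph
with $m$ priced edges, and $n$ requests arrive one at a time. Each asks
for up to $k$ edge-disjoint paths between two vertices. Offline, the
problem has a $2$-approximation for every $k$. Online, the best known
competitive ratio grows linearly with $k$, unless some connectivity is
given up. Is this growth necessary? The question has been open since the
work of Gupta, Krishnaswamy and Ravi (STOC 2009).

\medskip
We show that it is not necessary when the requests arrive in random
order. We give a deterministic polynomial-time algorithm that meets all
requirements exactly and is $\operatorname{polylog}(mn)$-competitive, for
arbitrary pairs and arbitrary requirements. The analysis is
learning-theoretic: every network has a short sketch certifying which
requests it nearly serves, so by Occam's razor a solution to a sample
also helps unseen requests. As consequences, we obtain polylogarithmic
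guarantees, independent of $k$, for the prophet and rent-or-buy versions
of the problem.
\end{abstract}

\section{Introduction}

In online \emph{survivable network design} (SNDP), an undirected
multigraph $G=(V,E)$ with $m$ edges and non-negative edge costs is known
in advance, and $n$ requests are revealed one at a time. A request
$(s,t,r)$ asks for $r$ edge-disjoint paths between $s$ and $t$, and the
algorithm must immediately buy edges to satisfy it. Each edge can be
bought once, and purchases are final. Let $k$ be the largest requirement.
If all requests are known, Jain's algorithm~\cite{Jain} gives a
$2$-approximation, however large $k$ is. How much of this survives online?

For $k=1$ the competitive ratio is $\Theta(\log n)$~\cite{IW,BC}. Gupta,
Krishnaswamy and Ravi~\cite{GKR} gave the first algorithm for general $k$,
with ratio $\tilde O(k\log^3|V|)$. Whether the linear dependence on $k$
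can be removed has remained open; see the discussion in~\cite{DEHLS}.
Later work avoids it by weakening the requirements. Dehghani et
al.~\cite{DEHLS} obtain a polylogarithmic ratio while providing half of
the requested paths, and Hajiaghayi and Seddighin~\cite{HS} recently made
the loss in connectivity arbitrarily small.

For set cover, a similar gap between online and offline closes when the
requests arrive in uniformly random order~\cite{GKL21}. Gupta, Molinaro
and Russo~\cite{GMR} explained this through online learning, and singled
out covering problems with box constraints as the next challenge. SNDP is
a demanding problem of this kind. Its variables are capped at one, a single
request brings exponentially many cut constraints, and sampling edges
independently does not round its linear program even for $k=1$. Moreover,
for general set systems whose constraints arrive in batches, efficient
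algorithms lose the logarithm of the batch size even in random
order~\cite{GKL21}. Covering the cuts of SNDP as such a set system is what
costs the factor $k$ in~\cite{GKR}.

\subsection{Our Results}

We remove the dependence on $k$ in the random-order model, and in two
settings that reduce to it.

\begin{theorem*}
For arbitrary pairs and arbitrary requirements, all met exactly, there are
polynomial-time algorithms with ratio $O(\log^{24} m\,\log^3 n)$ for
\begin{enumerate}[nosep,label=(\roman*)]
\item online SNDP in random order,
\item prophet SNDP, given one sample from each distribution, and
\item rent-or-buy SNDP.
\end{enumerate}
\end{theorem*}

The algorithm for (i) is deterministic and knows neither $n$ nor the
optimal cost. To our knowledge, these are the first polylogarithmic
guarantees for these problems that hold for all $k$. A logarithmic loss in
(i) is unavoidable already for Steiner tree~\cite{GGLS,GS}. We have not
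tried to optimize the exponents, and the adversarial-order question
remains open.

\subsection{Our Techniques}

The algorithm serves each request greedily, and from time to time it buys
an offline solution for a batch of recent requests. The task is to show
that this solution makes \emph{future} requests cheap.

Consider first $k=1$. Let $R$ be a forest of cost $C$ that serves $q$
sampled pairs. Choose $O(C/\kappa)$ \emph{portals} so that every vertex in
a component of cost more than $\kappa$ is within distance $\kappa$ of a
portal, and record which portals are connected in $R$. This record is a
sketch of $R$. Say that it accepts a pair if the endpoints are close to
each other or to connected portals. It accepts the whole sample, and every
accepted pair is cheap once $R$ is bought. The sketch has only
$\tilde O(C/\kappa)$ bits, so by Occam's razor~\cite{BEHW} it rejects only
an $\tilde O(C/(\kappa q))$ fraction of the unseen pairs. Hence a new
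request costs $\tilde O(C/q)$ in expectation.

Two things go wrong for large $k$.
\begin{enumerate}
\item A request uses many paths, and describing each of them costs a
  factor $k$. We therefore describe cuts, and aim only to shrink each
  request's \emph{deficit} by a $1/\operatorname{polylog}$ fraction in each
  batch. Call a cut \emph{weak} if $R$ leaves it close to the old
  connectivity of some pair that it separates. Only weak cuts can block
  our progress. The sketch lists sets of portals that no weak cut splits
  substantially. A cut that does split one of these sets can be ignored,
  for \emph{every} request.
\item The remaining cuts must be cheap to cover, although many requests
  may rely on the same edges of $R$. We show that edges need to be shared
  only among terminals that weak cuts do not separate. Weak cuts are only
  approximately minimum, so they do not form a Gomory--Hu tree, and each
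  uncrossing step loses some connectivity. We find a decomposition in
  which each terminal takes part in logarithmically many such steps.
\end{enumerate}

\textbf{Paper Organization:} Section~\ref{sec:tools} collects tools.
Section~\ref{sec:alg} gives the algorithm, and analyzes it assuming that
short sketches exist. Section~\ref{sec:sketch} constructs the sketches,
and Section~\ref{sec:apps} has the applications.

\subsection{Related Work}

See~\cite{GS} for a survey of random-order models. Learning-based
algorithms are known for set cover, covering programs, multicover and
facility location~\cite{GKL21,GKL24,GMR}, and for node-weighted Steiner
forest~\cite{KLLY}. These learn a fractional solution and sample from it,
whereas we apply uniform convergence to integral solutions. Dehghani et
al.~\cite{DEHLS} study stochastic arrivals for single-source SNDP with a
common requirement. Logarithmic ratios in adversarial order are known for
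tree and connectivity augmentation~\cite{NUW,GHL}.

Several of our ingredients are borrowed. Solving a sample and augmenting
greedily comes from~\cite{GKPR,GGLS}. That terminals can be cheaply
connected to one another is used for single-source problems
in~\cite{CK,ChK,DEHLS}. Our uncrossing is an approximate form of that of
Gomory and Hu~\cite{GH}, the random selection in Claim~\ref{clm:blocks} is
the usual one for unique coverage~\cite{DFHS}, and the ghost-sample
argument is that of Vapnik and Chervonenkis~\cite{VC}.

\section{Cuts and Multiflows}\label{sec:tools}

We assume that the instance is feasible, that $m,n\ge2$, and that $G$ has
no isolated vertices. Let $L:=\lceil\log_2(4m)\rceil$, so that
$|V|\le 2^{L-1}$. Let $\OPT$ be the optimal offline cost.

For $J\sse E$, let $c(J)$ be its cost, $d_J(B)$ the number of its edges
with exactly one end in the vertex set $B$, and $J[B]$ the set of its edges
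with both ends in $B$. We write $H+J$ for the union of two edge sets. By
Menger's theorem, the edge-connectivity $\lambda_J(x,y)$ is the minimum of
$d_J(B)$ over the cuts $B$ that separate $x$ from $y$. We use the standard
inequalities
\begin{align}
 d_J(A\cap B)+d_J(A\cup B)&\le d_J(A)+d_J(B), \label{eq:sub}\\
 d_J(A\sm B)+d_J(B\sm A)&\le d_J(A)+d_J(B), \label{eq:posi}\\
 \lambda_J(x,z)&\ge\min\{\lambda_J(x,y),\lambda_J(y,z)\}. \label{eq:trans}
\end{align}
For a request $f=(s,t,r)$, a set $F\sse E$ and an integer $\delta\ge0$, the
cost of reaching deficit $\delta$ is
\[
 \aug_\delta(f,F):=\min\{c(Z)\;:\;\lambda_{F+Z}(s,t)\ge r-\delta\}.
\]
This is a minimum-cost flow problem. Its value is non-increasing in $F$
and in $\delta$, is at most $\OPT$, and is zero for $\delta=m$.

\begin{theorem}[Lov\'asz~\cite{Lov}, Cherkassky~\cite{Che}]\label{thm:LC}
Consider a multigraph with at least two terminals, in which every other
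vertex has even degree. There is a family of edge-disjoint paths between
distinct terminals such that the number of paths ending at each terminal
equals the size of a minimum cut separating it from all other terminals.
\end{theorem}

We need the following consequence, proved in Appendix~\ref{app:split}. It
divides an edge set among groups of terminals, so that each group keeps
what it needs for the cuts that avoid the other groups.

\begin{lemma}[Sharing Lemma]\label{lem:share}
Let $H,J$ be disjoint edge sets, and let $X_1,\dots,X_g$ be disjoint
nonempty vertex sets. There are $J_1,\dots,J_g\sse J$ with
$\sum_a c(J_a)\le 6c(J)$ and the following property. If $B$ is disjoint from
all $X_{a'}$ with $a'\ne a$, then some $B'\sse B$ satisfies
\[
 B'\cap X_a=B\cap X_a \qquad\text{and}\qquad d_{H+J}(B')\le d_{H+J_a}(B).
\]
\end{lemma}

\section{From Sketches to Competitiveness}\label{sec:alg}

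\subsection{The \textsc{RO-SNDP} Algorithm}

Let $\beta=O(L^6)$ be the integer from Theorem~\ref{thm:sketch} below.
Define
\[
 \delta_0:=m,\qquad \delta_{j+1}:=\delta_j-\lceil\delta_j/(\beta+1)\rceil .
\]
This sequence first reaches $0$ at some index $D=O(\beta L)=O(L^7)$. The
algorithm works in \emph{epochs}, each consisting of $D$ \emph{batches},
until the input ends. Ties are broken by a fixed rule, so that $Z_f$
depends only on $f$, $j$ and $F^\circ$.

\begin{algorithm}[h]
\caption{\ALG}
$F\gets\emptyset$\\
\For(\tcp*[f]{\textsc{Epoch}}){$q=1,2,4,\dots$}{
 \For(\tcp*[f]{\textsc{Batch}}){$j=0,\dots,D-1$}{
  $F^\circ\gets F$\\
  \ForEach{of the next $2q-1$ requests $f$}{
   Add to $F$ a set $Z_f$ attaining $\aug_{\delta_j}(f,F^\circ)$.\label{ln:partial}\\
   Add to $F$ a set attaining $\aug_0(f,F)$.\label{ln:backup}\\
   \If{$f$ is the $q$-th request of the batch}{
    Add to $F$ a $2$-approximate solution~\cite{Jain} for these $q$ requests.\label{ln:solve}}
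  }
 }
}
\end{algorithm}

Line~\ref{ln:backup} satisfies each request on arrival, and every step
takes polynomial time.

\begin{theorem}\label{thm:main}
In random order, the expected cost of \ALG{} is
$O(\log^{24}m\,\log^3 n)\cdot\OPT$.
\end{theorem}

\subsection{Sketches}

Sketches appear only in the analysis. Fix disjoint edge sets $H$ and $R$,
which play the roles of the old network and a new solution. Fix also an
integer $\eta\ge0$, and let $h:=160$.

\begin{definition}[Weak and Tight Sets]
A vertex set $A$ is \emph{weak}, with \emph{witness} $(a,b)$, if $a\in A$,
$b\notin A$ and
\[ d_{H+R}(A)\le\lambda_H(a,b)+\eta . \]
A cut \emph{straddles} a vertex set $Q$ if each of its two sides contains
at least $h$ vertices of $Q$. The set $Q$ is \emph{tight} if no weak set
straddles it.
\end{definition}

The complement of a weak set is weak, and a subset of a tight set is tight.

\begin{definition}[Sketch]
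A \emph{sketch} consists of a family $\cQ$ of nonempty vertex sets, a vertex
set $\Pi$, and a function $\omega$ from unordered pairs in $\Pi$ to
$\{0,\dots,m\}$ that obeys \eqref{eq:trans}. Its \emph{size} is
$|\Pi|+\sum_{Q\in\cQ}|Q|$. It \emph{vouches for} a cut $B$ \emph{at level}
$y$ if $B$ straddles some $Q\in\cQ$, or if $B$ separates some $x,x'\in\Pi$
with $\omega(x,x')\ge y$. It is \emph{sound} if all sets in $\cQ$ are tight
and $\omega=\lambda_{H+R}$ on $\Pi$.
\end{definition}

Only soundness refers to $H$, $R$ and $\eta$. The function $\omega$ is
determined by a maximum-weight spanning tree on $\Pi$. We can therefore
encode each vertex of a set $Q$ by its name and an end-of-set flag, and
each vertex of $\Pi$ by its name, its parent and a weight. This takes one
symbol per listed vertex, from an alphabet of size at most
$(4m)^3\le 2^{3L}$, including a blank. Hence
\begin{equation}\label{eq:count}
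 \text{there are at most $2^{u/2}$ sketches of size at most $u/(8L)$.}
\end{equation}

The next statement is our main structural result. It is proved in
Section~\ref{sec:sketch}.

\begin{theorem}[Sketch Theorem]\label{thm:sketch}
There are positive integers $\alpha=O(L^{10})$ and $\beta=O(L^6)$, depending
only on $L$, such that the following holds for all $H,R,\eta$ and every
integer $u\ge1$. For every set $W$ of at most $2u$ vertices there is a sound
sketch of size at most $u/(8L)$ with this property. For all distinct
$s,t\in W$ there is a set $Z\sse R$ with $c(Z)\le\alpha\, c(R)/u$ such that,
with
\[ y:=\lambda_{H+R}(s,t)-\beta\eta, \]
every cut $B$ separating $s$ from $t$ is either vouched for at level $y$ or
has $d_{H+Z}(B)\ge y$.
\end{theorem}

\subsection{Short Sketches Imply Generalization}

\begin{lemma}[Generalization]\label{lem:gen}
Let $\delta\ge1$ and $\delta':=\delta-\lceil\delta/(\beta+1)\rceil$. Let $q$
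be a power of two and $\ell:=\log_2(2q)$. Let $H\sse E$, and let $T$ be a
collection of $2q$ requests, each with $\aug_\delta(f,H)$ attained by the
empty set and with $\aug_0(f,\emptyset)\le C$. Let $S$ be a uniformly random
half of $T$, and let $R$ be any edge set of cost at most $C$, depending
arbitrarily on $S$, that satisfies all requests in $S$. Then
\[
 \EE\bigg[\sum_{f\in T\sm S}\aug_{\delta'}(f,H+R)\bigg]\le 4\alpha\ell^2C .
\]
\end{lemma}

\begin{proof}
Replace $R$ by $R\sm H$; then $H+R$ satisfies $S$. Set
$\eta:=\lfloor(\delta-1)/(\beta+1)\rfloor$, so that $\delta'=\delta-\eta-1$
and $\beta\eta\le\delta'$. Fix an integer $u\ge1$ and let
$\kappa:=\alpha C/u$. Call a sketch \emph{short} if its size is at most
$u/(8L)$.

Say that a sketch \emph{accepts} $f=(s,t,r)$ if there is a set $Z\sse E$ of
cost at most $\kappa$ such that every $s$--$t$ cut $B$ is vouched for at
level $r-\delta'$ or has $d_{H+Z}(B)\ge r-\delta'$. Acceptance does not
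depend on $S$ or $R$.

(\emph{Accepted requests are cheap.}) Suppose that a sound sketch accepts
$f\in T$ using $Z$, and let $B$ be an $s$--$t$ cut that it vouches for. If
$B$ separates a pair of $\Pi$ with $\omega\ge r-\delta'$, then
$d_{H+R}(B)\ge r-\delta'$. Otherwise $B$ straddles a tight set and so is not
weak, which gives
\[ d_{H+R}(B)\ge\lambda_H(s,t)+\eta+1\ge r-\delta+\eta+1=r-\delta' . \]
All other $s$--$t$ cuts are handled by $Z$. Hence
$\aug_{\delta'}(f,H+R)\le\kappa$.

(\emph{A few sketches accept the sample.}) Fix $S$ and $R$, and let
$S'\sse S$ be nonempty. Draw $u$ requests independently and uniformly from
$S'$, and apply Theorem~\ref{thm:sketch} to their endpoints. Each of them has
$\lambda_{H+R}(s,t)-\beta\eta\ge r-\delta'$, so some short sound sketch
accepts all of them. If every short sound sketch accepted less than half of
$S'$, then by \eqref{eq:count} this would have probability at most
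$2^{u/2}2^{-u}<1$. So some short sound sketch accepts at least half of $S'$.
Repeating on the rest, we find $\ell$ short sound sketches such that every
request in $S$ is accepted by one of them.

(\emph{Occam's razor.}) Let $N_u$ count the requests of $T\sm S$ with
$\aug_{\delta'}(f,H+R)>\kappa$. Each of these is rejected by all $\ell$
sketches. There are at most $2^{u\ell/2}$ tuples of $\ell$ short sketches.
If a fixed tuple rejects at least $x$ requests of $T$, then $S$ avoids all
of them with probability at most $2^{-x}$. Thus
$\Pr[N_u\ge x]\le 2^{u\ell/2-x}$, and $\EE[N_u]\le u\ell/2+2\le 3u\ell$.

Finally, every $v\in[0,\alpha C]$ satisfies
$v\le \alpha C/2^\ell+\sum_{i=1}^\ell(\alpha C/2^i)\,\mathbf 1[v>\alpha C/2^i]$.
Applying this to each term and using $u=2^i$, the expected sum is at most
$q\cdot\alpha C/(2q)+\ell\cdot3\ell\alpha C\le4\alpha\ell^2C$.
\end{proof}

\subsection{Generalization Implies Competitiveness}

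\begin{lemma}[Progress in One Batch]\label{lem:batch}
Consider batch $j$ of epoch $q$, and let $F^\circ$ and $F^\bullet$ be the
purchased sets at its start and end. Let $f^\star$ be the request at any
fixed later position. Then, with $\ell=\log_2(2q)$,
\[
 \EE[\aug_{\delta_{j+1}}(f^\star,F^\bullet)]\le
 \EE[\aug_{\delta_j}(f^\star,F^\circ)]+8\alpha\ell^2\,\OPT/q .
\]
\end{lemma}

\begin{proof}
Condition on everything before the batch, and on the unordered collection
$T$ formed by $f^\star$ and the $2q-1$ requests of the batch. This fixes
$F^\circ$. For every $f\in T$, including $f^\star$, define $Z_f$ as in
Line~\ref{ln:partial}. Then $H:=F^\circ+\bigcup_{f\in T}Z_f$ is fixed too,
and every request of $T$ has deficit at most $\delta_j$ in $H$.

The first $q$ requests of the batch form a uniformly random half $S$ of
$T$. The solution $R$ bought in Line~\ref{ln:solve} satisfies $S$ and costs
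at most $2\,\OPT$. Given $S$ and $R$, the request $f^\star$ is uniform in
$T\sm S$. So Lemma~\ref{lem:gen} gives
$\EE[\aug_{\delta_{j+1}}(f^\star,H+R)]\le8\alpha\ell^2\,\OPT/q$.
Since $F^\bullet+Z_{f^\star}$ contains $H+R$, we have
\[
 \aug_{\delta_{j+1}}(f^\star,F^\bullet)\le c(Z_{f^\star})+\aug_{\delta_{j+1}}(f^\star,H+R),
\]
and $c(Z_{f^\star})=\aug_{\delta_j}(f^\star,F^\circ)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F_q$ be the purchased set at the end of epoch $q$, and let $f^\star$ be
the request at a fixed position in epoch $2q$. Apply Lemma~\ref{lem:batch}
to the $D$ batches of epoch $q$. As $\aug_{\delta_0}=0$ and $\delta_D=0$,
\[ \EE[\aug_0(f^\star,F_q)]\le 8D\alpha\ell^2\,\OPT/q . \]
Lines~\ref{ln:partial} and~\ref{ln:backup} each spend at most
$\aug_0(f^\star,F_q)$ on $f^\star$. Epoch $2q$ has fewer than $4qD$ requests,
so these lines cost at most $64D^2\alpha\ell^2\,\OPT$ in expectation over that
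epoch. In the first epoch they cost at most $2D\,\OPT$, and
Line~\ref{ln:solve} costs at most $2D\,\OPT$ per epoch. There are $O(\log n)$
epochs, $\ell=O(\log n)$, and $D^2\alpha=O(L^{24})$.
\end{proof}

\section{Sketching a Survivable Network}\label{sec:sketch}

We now prove Theorem~\ref{thm:sketch}. Fix $H,R,\eta$ and write
$\lambda:=\lambda_{H+R}$. It is convenient to add an isolated vertex $z$,
which changes no cut value and is never listed in a sketch. In this section
cuts are subsets of $V\cup\{z\}$, and $\bar A$ is the complement in that set.

\subsection{Pockets}

A pocket is a set into which any cut can be pushed at a small loss.

\begin{definition}[Pocket]
A vertex set $P$ is a \emph{$\sigma$-pocket} with \emph{hub} $b\notin P$ if
\[
 d_H(B\cap P)+d_R(P)\le d_H(B)+\sigma\qquad\text{for all }B\not\ni b .
\]
\end{definition}

For example, $V$ is a $0$-pocket with hub $z$.

\begin{lemma}[Properties of Pockets]\label{lem:pocket}
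\leavevmode
\begin{enumerate}[nosep,label=(\alph*)]
\item If $A$ is weak with witness $(a,b)$, then $d_R(A)\le\eta$, the set $A$
 is an $\eta$-pocket with hub $b$, and $\bar A$ is an $\eta$-pocket with hub $a$.
\item If $P$ is a $\sigma$-pocket with hub $b$, and $P'$ is a $\sigma'$-pocket
 whose hub is not in $P$, then $P\cap P'$ is a $(\sigma+\sigma')$-pocket with hub $b$.
\item If $P$ is a $\sigma$-pocket with hub $b$, then
 $d_{H+J}(B\cap P)\le d_{H+J[P]}(B)+\sigma$ for all $J\sse R$ and $B\not\ni b$.
\item If $A$ and $A'$ are weak, then $A\sm A'$ or $A'\sm A$ is a $5\eta$-pocket.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $d_H(A)\ge\lambda_H(a,b)$, so $d_R(A)\le\eta$. If $b\notin B$, then
$A\cup B$ separates $a$ from $b$. By \eqref{eq:sub},
\[
 d_H(B\cap A)+d_R(A)\le d_H(B)+d_{H+R}(A)-\lambda_H(a,b)\le d_H(B)+\eta .
\]
The complement is symmetric.

(b) Apply the definition to $P$ and $B$, and then to $P'$ and $B\cap P$, which
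avoids the hub of $P'$. Add the two inequalities, and use
$d_R(P\cap P')\le d_R(P)+d_R(P')$.

(c) An edge of $J$ that leaves $B\cap P$ either leaves $P$, or belongs to
$J[P]$ and leaves $B$.

(d) Let the witnesses be $(a,b)$ and $(a',b')$. By \eqref{eq:posi} and
symmetry, we may assume that $P:=A\sm A'$ has $d_H(P)\le d_H(A)$. If $b\in A'$,
then the hub of $A$ is not in $\bar{A'}$, and $P=\bar{A'}\cap A$ is a
$2\eta$-pocket by (a) and (b).

So let $b\notin A'$. We claim that
\begin{equation}\label{eq:super}
 d_H(P)\le d_H(B)+3\eta\qquad\text{whenever }P\sse B\text{ and }b\notin B .
\end{equation}
Put $B_1:=B\cap A$, so that $P\sse B_1\sse A$ and $d_H(B_1)\le d_H(B)+\eta$.
If $a'\notin B_1$, we push $B_1$ into the pocket $\bar{A'}$ and obtain
$d_H(P)\le d_H(B_1)+\eta$. If $a'\in B_1$, we push $\bar{B_1}$ into $\bar{A'}$
and obtain $d_H(B_1\cup A')\le d_H(B_1)+\eta$. Here $B_1\cup A'=A\cup A'$
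separates $a$ from $b$, so
\[ d_H(B_1\cup A')\ge\lambda_H(a,b)\ge d_H(A)-\eta\ge d_H(P)-\eta . \]
This proves \eqref{eq:super}. For any $B\not\ni b$, apply \eqref{eq:super} to
$B\cup P$ and use \eqref{eq:sub}, to get $d_H(B\cap P)\le d_H(B)+3\eta$. Since
$d_R(P)\le d_R(A)+d_R(A')\le2\eta$, the set $P$ is a $5\eta$-pocket with hub $b$.
\end{proof}

\subsection{Eliminating Terminals}

We build the sketch by repeatedly merging some terminals into others. For a
set $W$ of terminals and $s\in W$, let
$\rho(s):=\max_{v\in W\sm\{s\}}\lambda(s,v)$.

\begin{lemma}[Elimination]\label{lem:elim}
Let $W\sse V$ have $p\ge30000L^2$ vertices. There are a set $W^-\sse W$ of size
$\Omega(p/L^4)$ and a family $\cQ$ of tight sets of total size at most
$|W^-|/(32L)$, such that the following holds. Each $s\in W^-$ has a terminal
$\pi(s)\in W\sm W^-$ and a set $Z_s\sse R$ of cost $O(L^5c(R)/p)$ with
\begin{enumerate}[nosep,label=(\roman*)]
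\item $\lambda(s,\pi(s))\ge\rho(s)-8L\eta$, and
\item $d_{H+Z_s}(B)\ge\rho(s)-8L\eta$ for every cut $B$ that separates $s$ from
 $\pi(s)$ and straddles no set in $\cQ$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sketch}, assuming Lemma~\ref{lem:elim}]
If $u/(16L)<30000L^2$, take the empty sketch and $Z=R$; this is allowed as we
may take $\alpha\ge480000L^3$.

Otherwise start with $W_0:=W$. While $|W_i|>u/(16L)$, apply
Lemma~\ref{lem:elim} to $W_i$ and put $W_{i+1}:=W_i\sm W_i^-$. Each phase
removes an $\Omega(1/L^4)$ fraction of the terminals, so the number of phases
is at most some $\varphi=O(L^4\log L)$ that depends only on $L$. Let
$\beta:=8L\varphi$. The sketch consists of all nonempty tight sets produced,
the last terminal set as $\Pi$, and $\omega:=\lambda$. It is sound, and its size
is at most $2u/(32L)+u/(16L)=u/(8L)$.

Given $s\ne t$ in $W$, follow them through the phases. Start with
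$(s_0,t_0):=(s,t)$. In phase $i$, replace each endpoint that lies in $W_i^-$ by
its image under $\pi$, and stop if the endpoints coincide. While $s_i\ne t_i$,
both $\rho(s_i)$ and $\rho(t_i)$, taken in $W_i$, are at least
$\lambda(s_i,t_i)$. So (i) and \eqref{eq:trans} show by induction that
$\lambda(s_i,t_i)\ge\lambda(s,t)-8L\eta\, i$.

Let $Z$ be the union of the sets $Z_x$ over all replaced endpoints $x$. An
$s$--$t$ cut either separates some such $x$ from $\pi(x)$, or separates the
final pair. In the first case, by (ii), it straddles a set of the sketch or has
$d_{H+Z}\ge y$. In the second case it separates two vertices of $\Pi$ with
$\omega\ge y$. Finally, the numbers $|W_i|$ decrease geometrically at rate
$1-\Omega(1/L^4)$ and stay above $u/(16L)$, so $\sum_i1/|W_i|=O(L^5/u)$. Hence
$c(Z)=O(L^{10}c(R)/u)$.
\end{proof}

The rest of this section proves Lemma~\ref{lem:elim}. We first find blocks of
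terminals on which the weak sets are almost nested. We then give each block its
own edges, and cut the blocks into clusters that are small or tight. Finally,
we sample portals in each cluster.

\subsection{Finding Blocks}

Call $v\in W\sm\{s\}$ a \emph{partner} of $s$ if $\lambda(s,v)=\rho(s)$. A
\emph{couple} is a pair of terminals that are partners of each other.

\begin{claim}\label{clm:blocks}
There are $5L\eta$-pockets $P_1,\dots,P_g$ with hubs $b_1,\dots,b_g$, and
nonempty \emph{blocks} $X_a\sse W\cap P_a$ of total size $N$, such that:
\begin{enumerate}[nosep,label=(B\arabic*)]
\item\label{B1} $N=\Omega(p/L^4)$ and $g\le N/10$.
\item\label{B2} $P_a$ is disjoint from $X_{a'}$ for all $a'\ne a$.
\item\label{B3} If $A$ and $A'$ are weak and do not contain $b_a$, then one of
 $A\sm A'$ and $A'\sm A$ contains fewer than $h$ vertices of $X_a$.
\item\label{B4} Call $s\in X_a$ \emph{regular} if it has a partner in $X_a$ or a
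 partner outside $P_a$. At most $N/10$ vertices of the blocks are not regular.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\mu$ be the maximum number of disjoint couples. If $\mu\ge p/(160L^2)$, let
the \emph{items} be $\mu$ disjoint couples. Otherwise let them be the $p$
singletons of $W$. In both cases there are $\nu\ge p/(160L^2)\ge160$ items. A
\emph{point} is a terminal that belongs to an item.

For $0\le i\le L-1$ put $\sigma_i:=5\eta(L-1-i)$. A pocket \emph{of scale $i$} is
a $\sigma_i$-pocket that contains at most $2^i$ points. For $i=0,1,\dots,L-1$ in
turn, do the following. As long as some pocket of scale $i$ meets at least $80$
unassigned items, choose one that meets the most, and assign these items to it.
Since $V$ has scale $L-1$, at least $\nu/2$ items get assigned.

A chosen pocket and its items have \emph{class} $(i,j)$ if it was chosen at scale
$i$ and received a number of items in $[2^j,2^{j+1})$. There are at most $L^2$
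classes. Fix a class $(i,j)$ with $\nu_0\ge\nu/(2L^2)$ items, and ignore all
others. When the first pocket of this class was chosen, all items of the class
were unassigned. By the greedy rule, each pocket of the class therefore meets
fewer than $2^{j+1}$ items of the class. So it meets no more items of other
pockets than it has of its own.

Select each pocket of the class independently with probability $1/4$. Retain an
item if its pocket is selected and no other selected pocket meets it. An item
that meets $y$ other pockets is retained with probability at least
$\frac14(1-y/4)$, and these numbers $y$ add up to at most $\nu_0$. So for some
selection at least $\nu_0/8$ items are retained. Let $P_1,\dots,P_g$ be the
selected pockets that have retained items, and let $X_a$ consist of the points of
these items that lie in $P_a$. Then \ref{B2} holds. Moreover
$N\ge\nu_0/8\ge\nu/(16L^2)$ and $g\le\nu_0/80$, which gives \ref{B1}.

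(\emph{Proof of \ref{B3}.}) Note that $i\ge1$. The items of our class were still
unassigned at the end of scale $i-1$. Hence
\begin{equation}\label{eq:lower}
 \text{every pocket of scale $i-1$ contains fewer than $2\cdot80=h$ vertices of $X_a$.}
\end{equation}
By Lemma~\ref{lem:pocket}(a,b), the sets $A\cap P_a$ and $A'\cap P_a$ are
$\sigma_{i-1}$-pockets. If one of them has at most $2^{i-1}$ points, then
\eqref{eq:lower} finishes the proof. Otherwise $P_a\sm A$ and $P_a\sm A'$ both
have fewer than $2^{i-1}$ points. By Lemma~\ref{lem:pocket}(d) and symmetry, we
may assume that $A\sm A'$ is a $5\eta$-pocket. It does not contain $b_a$, so
$(A\sm A')\cap P_a$ is a pocket of scale $i-1$, and \eqref{eq:lower} applies again.

(\emph{Proof of \ref{B4}.}) If the items are couples, then the mate of
$s\in X_a$ is either in $X_a$ or outside $P_a$, so $s$ is regular. Suppose the
items are singletons. Then $N\ge p/(16L^2)>10\mu$, and it suffices to show that at
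most $\mu$ block vertices are not regular.

Let $K(s)$ consist of $s$ and its partners. If $s\in X_a$ is not regular, then
$K(s)\sse P_a$, and by \ref{B2} no partner of $s$ lies in any block. Suppose that
$K(s)$ and $K(s')$ intersect, for distinct non-regular $s,s'$ with
$\rho(s)\le\rho(s')$. Then \eqref{eq:trans} makes $s'$ a partner of $s$, a
contradiction. So these sets are disjoint. Each of them contains a couple.
Indeed, take $v,v'\in K(s)$ with $\lambda(v,v')$ maximum. This value is at least
$\rho(s)$, so by \eqref{eq:trans} any terminal with higher connectivity to $v$ or
$v'$ would also lie in $K(s)$, contradicting the choice of $v,v'$.
\end{proof}

\subsection{Cutting Blocks into Clusters}

A \emph{cluster} of \emph{loss} $\theta$ is a pair $(X,J)$, where $X$ is a subset
of a block and $J\sse R$, together with a \emph{target} $\tau(s)\ne s$ for each
regular $s\in X$, such that
\begin{equation}\label{eq:cluster}
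 \lambda_{H+J}(s,\tau(s))\ge\rho(s)-\theta .
\end{equation}
A target may be any vertex. It is \emph{external} if it is not in $X$.

\textbf{Initial clusters.} Apply Lemma~\ref{lem:share} to $H$, $R$ and the blocks,
to get $J_1,\dots,J_g$ of total cost at most $6c(R)$. If $b_a\notin B$, then
$B\cap P_a$ avoids the other blocks by \ref{B2}. Together with
Lemma~\ref{lem:pocket}(c), this gives a set $B'\sse B\cap P_a$ with
\[
 B'\cap X_a=B\cap X_a\qquad\text{and}\qquad d_{H+R}(B')\le d_{H+J_a}(B)+5L\eta .
\]
Let $s\in X_a$ be regular. If it has a partner $v\in X_a$, put $\tau(s):=v$. Any
cut separating $s$ from $v$ has a side $B$ that avoids $b_a$, and then $B'$
separates $s$ from $v$. Otherwise $s$ has a partner $v\notin P_a$, and we put
$\tau(s):=b_a$. If $B$ contains $s$ but not $b_a$, then $B'$ again separates $s$
from $v$. In both cases $d_{H+R}(B')\ge\rho(s)$. So $(X_a,J_a)$ is a cluster of
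loss $5L\eta$ with at most one external target.

\textbf{Splitting a cluster.} Let $A$ be weak with witness $(a_0,b_0)$. To
\emph{split} $(X,J)$ along $A$, form $(X\cap A,J[A])$ and $(X\sm A,J[\bar A])$.
In the first, every target outside $A$ is replaced by $b_0$. In the second, every
target inside $A$ is replaced by $a_0$.

\begin{claim}\label{clm:split}
Both parts are clusters. The loss grows by at most $\eta$, and the number of
distinct external targets grows by at most one.
\end{claim}

\begin{proof}
By symmetry, consider a regular $s\in X\cap A$. Take a cut separating $s$ from
its new target, and let $B$ be the side that avoids $b_0$. If the old target is in
$A$, then $B\cap A$ separates it from $s$. If not, then $s\in B$, and $B\cap A$
again separates $s$ from the old target. Now \eqref{eq:cluster} and
Lemma~\ref{lem:pocket}(a,c) give
$d_{H+J[A]}(B)\ge d_{H+J}(B\cap A)-\eta\ge\rho(s)-\theta-\eta$. The only new
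external target is $b_0$.
\end{proof}

\textbf{The recursion.} Let $M:=1000hL$. Process each cluster $(X,J)$ with
$X\sse X_a$ as follows.
\begin{enumerate}
\item If $|X|<M$, the cluster is \emph{final}.
\item Otherwise, if some weak set has at least $|X|/4$ vertices of $X$ on each
 side, split along it and process both parts.
\item Otherwise, each weak set avoiding $b_a$ is either \emph{low}, with fewer than
 $|X|/4$ vertices of $X$, or \emph{high}, with more than $3|X|/4$. Let $A^-$ be a
 low set with the most vertices of $X$, and $A^+$ a high set with the fewest. Split
 along $A^+$ and keep the inside, then split along $A^-$ and keep the outside. Skip
 a split if the set in question does not exist. The resulting cluster is final.
\end{enumerate}

In the third case the remaining set $X^\circ$ has more than $|X|/2$ vertices, and
it is tight. To see this, let $A$ be a weak set, and complement it if necessary so
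that it avoids $b_a$. If $A$ is low, then
$|X\cap(A\sm A^-)|\le|X\cap(A^-\sm A)|$ by the choice of $A^-$. So
$|X^\circ\cap A|<h$ by \ref{B3}. If $A$ is high, then
$|X\cap(A^+\sm A)|\le|X\cap(A\sm A^+)|$, and so $|X^\circ\sm A|<h$.

A final cluster results from at most $\log_{4/3}|V|+2\le3L$ splits. Hence the final
clusters have the following properties.
\begin{enumerate}[nosep,label=(C\arabic*)]
\item\label{C1} Each has loss at most $8L\eta$, and is tight or has fewer than $M$
 vertices.
\item\label{C2} Their vertex sets are disjoint and contain at least $N/2$ vertices
 in total. Their edge sets cost at most $6c(R)$ in total.
\item\label{C3} Their numbers of distinct external targets add up to at most $N/5$.
\end{enumerate}
For \ref{C3}, the blocks with fewer than $M$ vertices contribute at most
$g\le N/10$. Every other final cluster has at least $M/4$ vertices and at most $4L$
external targets, so these contribute at most $16LN/M\le N/10$.

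\textbf{Making targets internal.} In a final cluster $(X,J)$, consider the regular
vertices that have the same target $v$, listed by non-increasing $\rho$. For each
vertex $s$ other than the first, let $\pi(s)$ be its predecessor in the list. For
the first, put $\pi(s):=v$ if $v\in X$, and leave $\pi(s)$ undefined otherwise.
Call $s$ a \emph{candidate} if $\pi(s)$ is defined. By \eqref{eq:trans} and \ref{C1},
every candidate satisfies
\begin{equation}\label{eq:cand}
 \pi(s)\in X\sm\{s\}\qquad\text{and}\qquad\lambda_{H+J}(s,\pi(s))\ge\rho(s)-8L\eta .
\end{equation}
Each vertex is the image under $\pi$ of at most two candidates. By \ref{B4},
\ref{C2} and \ref{C3}, there are at least $N/2-N/10-N/5=N/5$ candidates.

\subsection{Sampling Portals}

Fix a final cluster $(X,J)$ and let $w:=\lfloor|X|/M\rfloor$. Choose disjoint
$w$-element subsets $Q_1,\dots,Q_h$ of $X$ uniformly at random, and let $Q$ be their
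union. By \ref{C1}, the set $Q$ is tight; it is empty if $|X|<M$.

For $x\in X\sm Q_i$, apply Lemma~\ref{lem:share} to $H$, $J$ and the singletons of
$Q_i\cup\{x\}$, and let $J_{x,i}$ be the edge set that it gives to $x$. We fix one
outcome of the lemma for each set of singletons. If $x$ is uniform in $X\sm Q_i$,
then $Q_i\cup\{x\}$ is a uniformly random set of size $w+1$, and $x$ is uniform within
it. Therefore
\[
 \EE\bigg[\sum_{x\in X\sm Q_i}c(J_{x,i})\bigg]\le|X|\cdot\frac{6c(J)}{w+1}\le6M\,c(J).
\]
Let $J_x$ be the union of the sets $J_{x,i}$ over all $i$ with $x\notin Q_i$. Fix a
choice of $Q_1,\dots,Q_h$ for which $\sum_{x\in X}c(J_x)\le6hM\,c(J)$. For each
candidate $s\in X$, put $Z_s:=J_s+J_{\pi(s)}$.

\begin{claim}\label{clm:portal}
If a cut separates a candidate $s\in X$ from $\pi(s)$ and does not straddle $Q$, then
it has at least $\rho(s)-8L\eta$ edges in $H+Z_s$.
\end{claim}

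\begin{proof}
One side $B$ of the cut has fewer than $h$ vertices of $Q$, so it is disjoint from
some $Q_i$. It contains exactly one of $s$ and $\pi(s)$, say $x$, and $x\notin Q_i$.
Lemma~\ref{lem:share} gives a set $B'$ with $x\in B'\sse B$ and
$d_{H+J}(B')\le d_{H+J_{x,i}}(B)\le d_{H+Z_s}(B)$. This set separates $s$ from
$\pi(s)$, so \eqref{eq:cand} applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:elim}]
Let $\cQ$ consist of the sets $Q$ of all final clusters. Each $J_x$ occurs in at most
three of the sets $Z_s$, so \ref{C2} gives $\sum_s c(Z_s)\le108hM\,c(R)$. By Markov's
inequality and \ref{B1}, at least $N/10$ candidates have
\[ c(Z_s)=O(L\,c(R)/N)=O(L^5c(R)/p). \]
The graph with edges $\{s,\pi(s)\}$ has an orientation with out-degrees at most one,
so it is $3$-colorable. Let $W^-$ be the largest color class among these cheap
candidates. Then $|W^-|\ge N/30$, and $\pi$ maps $W^-$ into $W\sm W^-$. Property (i)
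follows from \eqref{eq:cand}, and (ii) is Claim~\ref{clm:portal}. Finally,
$\sum_{Q\in\cQ}|Q|\le hN/M=N/(1000L)\le|W^-|/(32L)$.
\end{proof}

\section{Applications}\label{sec:apps}

Let $\Delta=O(\log^{24}m\,\log^3n)$ be the ratio of \ALG{} on inputs with at most $n$
requests.

\subsection{Prophet Survivable Network Design}

In the prophet model, the requests are drawn independently from $n$ distributions and
arrive in a fixed order. The benchmark is the expected offline optimum. Gupta, Kehne
and Levin~\cite{GKL24} give a reduction for every problem in which augmentation costs
can only decrease as more is bought. It turns a $\Delta$-competitive random-order
algorithm into a $2\Delta$-competitive prophet algorithm that sees just one sample from
each distribution. SNDP has this property, so we obtain the following.

\begin{corollary}
Prophet SNDP has a polynomial-time $2\Delta$-competitive algorithm that uses one sample
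from each distribution.
\end{corollary}

\subsection{Rent-or-Buy Survivable Network Design}

In this offline problem we are given $n$ requests and a number $\Lambda\ge1$. An edge $e$
can be bought for all requests at price $\Lambda c_e$, or rented by a single request at
price $c_e$. Each request must be satisfied by the bought edges together with the edges
that it rents.

\begin{corollary}
Rent-or-buy SNDP has a randomized polynomial-time $2\Delta$-approximation.
\end{corollary}

\begin{proof}
We follow the sample-and-augment scheme of~\cite{GKPR}. Order the requests at random,
and mark each independently with probability $1/\Lambda$. Run \ALG{} on the marked
requests and buy its output $F$. Each request $f$ then rents a set attaining
$\aug_0(f,F)$.

Let $C^\star$ be the optimal rent-or-buy cost. The edges that the optimum buys, together
with those that it rents for marked requests, satisfy all marked requests. Their
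expected cost under $c$ is at most $C^\star/\Lambda$. Hence
$\EE[c(F)]\le\Delta C^\star/\Lambda$, and we spend at most $\Delta C^\star$ on buying in
expectation.

Let $F_f\sse F$ be the solution built from the marked requests that precede $f$. It is
independent of whether $f$ is marked. If $f$ is marked, then serving it adds at least
$\aug_0(f,F_f)$ to $c(F)$. So the expected rent is at most
$\sum_f\EE[\aug_0(f,F_f)]\le\Lambda\,\EE[c(F)]\le\Delta C^\star$.
\end{proof}

\section{Closing Remarks}

In random order, survivable network design is as easy online as offline up to
polylogarithmic factors, for all connectivity requirements. The analysis uses nothing
about the offline solutions other than their cost and feasibility. Any cheap solution to
a sample reduces the deficits of unseen requests, because its effect on them has a short
description.

\paragraph{Future Directions.} The main question is whether a polylogarithmic ratio is
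possible in adversarial order. Theorem~\ref{thm:sketch} does not involve the arrival
order and may help, but an algorithm would then have to guess a sketch before seeing the
requests that justify it. Our exponents are far from the $\Omega(\log n)$ lower bound,
and it would be good to know whether $O(\log mn)$ is achievable, as it is for set cover.
Element connectivity is a natural next target.

\appendix

\section{Proof of the Sharing Lemma}\label{app:split}

If $g=1$, take $J_1=J$ and $B'=B$. Otherwise, let $I_a$ be an inclusion-minimal
minimizer of $d_{H+J}$ among the sets that contain $X_a$ and avoid all other $X_{a'}$.
For $a\ne a'$, the sets $I_a\sm I_{a'}$ and $I_{a'}\sm I_a$ are feasible for $a$ and $a'$
respectively. By \eqref{eq:posi} they are minimizers too, so the sets $I_a$ are disjoint.

Contract each $X_a$ to a terminal, and double every edge of $H+J$. Theorem~\ref{thm:LC}
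gives edge-disjoint paths between distinct terminals, of which $2d_{H+J}(I_a)$ end at
$X_a$. Let $J_a$ consist of the edges of $J$ that have an endpoint in $I_a$ or lie on a
path ending at $X_a$. An edge touches at most two of the sets $I_a$, and it lies on at
most two paths, each with two ends. So it belongs to at most six of the sets $J_a$.

Let $B$ avoid all $X_{a'}$ with $a'\ne a$, and put $B':=B\cap I_a$. Then
$B'\cap X_a=B\cap X_a$. Every path ending at $X_a$ leaves $B\cup I_a$ through an edge of
$H+J_a$, and each edge carries at most two paths. Hence
\[ d_{H+J_a}(B\cup I_a)\ge d_{H+J}(I_a)\ge d_{H+J_a}(I_a), \]
and \eqref{eq:sub} yields $d_{H+J_a}(B')\le d_{H+J_a}(B)$. Every edge of $J$ that leaves
$B'$ has an endpoint in $I_a$, so $d_{H+J}(B')=d_{H+J_a}(B')$. \qed

{\small
\begin{thebibliography}{DEH+18}

\bibitem[BC97]{BC} P.~Berman and C.~Coulston. On-line algorithms for Steiner tree
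problems. In \emph{STOC}, 1997.

\bibitem[BEHW87]{BEHW} A.~Blumer, A.~Ehrenfeucht, D.~Haussler, and M.~K. Warmuth.
Occam's razor. \emph{Information Processing Letters}, 24(6), 1987.

\bibitem[Che77]{Che} B.~V. Cherkassky. A solution of a problem on multicommodity flows
in a network. \emph{Ekonomika i Matematicheskie Metody}, 13(1), 1977.

\bibitem[CK08a]{ChK} C.~Chekuri and N.~Korula. Single-sink network design with vertex
connectivity requirements. In \emph{FSTTCS}, 2008.

\bibitem[CK08b]{CK} J.~Chuzhoy and S.~Khanna. Algorithms for single-source vertex
connectivity. In \emph{FOCS}, 2008.

\bibitem[DEH+18]{DEHLS} S.~Dehghani, S.~Ehsani, M.~Hajiaghayi, V.~Liaghat, and
S.~Seddighin. Greedy algorithms for online survivable network design. In \emph{ICALP},
2018.

\bibitem[DFHS08]{DFHS} E.~D. Demaine, U.~Feige, M.~Hajiaghayi, and M.~R. Salavatipour.
Combination can be hard: Approximability of the unique coverage problem. \emph{SIAM J.
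Comput.}, 38(4), 2008.

\bibitem[GGLS08]{GGLS} N.~Garg, A.~Gupta, S.~Leonardi, and P.~Sankowski. Stochastic
analyses for online combinatorial optimization problems. In \emph{SODA}, 2008.

\bibitem[GH61]{GH} R.~E. Gomory and T.~C. Hu. Multi-terminal network flows. \emph{J.
SIAM}, 9(4), 1961.

\bibitem[GHL26]{GHL} M.~Garg, F.~Hommelsheim, and A.~Lindermayr. Optimal online
weighted connectivity augmentation. arXiv:2610.42046, 2026.

\bibitem[GKL21]{GKL21} A.~Gupta, G.~Kehne, and R.~Levin. Random order online set cover
is as easy as offline. In \emph{FOCS}, 2021.

\bibitem[GKL24]{GKL24} A.~Gupta, G.~Kehne, and R.~Levin. Set covering with our eyes wide
shut. In \emph{SODA}, 2024.

\bibitem[GKPR07]{GKPR} A.~Gupta, A.~Kumar, M.~P\'al, and T.~Roughgarden. Approximation
via cost sharing: Simpler and better approximation algorithms for network design.
\emph{J. ACM}, 54(3), 2007.

\bibitem[GKR12]{GKR} A.~Gupta, R.~Krishnaswamy, and R.~Ravi. Online and stochastic
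survivable network design. \emph{SIAM J. Comput.}, 41(6), 2012. Preliminary version in
\emph{STOC} 2009.

\bibitem[GMR25]{GMR} A.~Gupta, M.~Molinaro, and M.~Russo. A learning perspective on
random-order covering problems. arXiv:2511.07283, 2025.

\bibitem[GS20]{GS} A.~Gupta and S.~Singla. Random-order models. In \emph{Beyond the
Worst-Case Analysis of Algorithms}. Cambridge University Press, 2020.

\bibitem[HS26]{HS} M.~Hajiaghayi and S.~Seddighin. Online survivable network design with
arbitrarily small connectivity loss. arXiv:2611.16521, 2026.

\bibitem[IW91]{IW} M.~Imase and B.~M. Waxman. Dynamic Steiner tree problem. \emph{SIAM
J. Discrete Math.}, 4(3), 1991.

\bibitem[Jai01]{Jain} K.~Jain. A factor 2 approximation algorithm for the generalized
Steiner network problem. \emph{Combinatorica}, 21(1), 2001.

\bibitem[KLLY26]{KLLY} J.~Koutsoutis, J.~Lerner, R.~Levin, and J.~Yu. Stochastic gradient
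meets randomized rounding: New algorithms for node-weighted Steiner problems.
arXiv:2608.06807, 2026.

\bibitem[Lov76]{Lov} L.~Lov\'asz. On some connectivity properties of Eulerian graphs.
\emph{Acta Math. Acad. Sci. Hungar.}, 28, 1976.

\bibitem[NUW22]{NUW} J.~Naor, S.~W. Umboh, and D.~P. Williamson. Tight bounds for online
weighted tree augmentation. \emph{Algorithmica}, 84, 2022.

\bibitem[VC71]{VC} V.~N. Vapnik and A.~Ya. Chervonenkis. On the uniform convergence of
relative frequencies of events to their probabilities. \emph{Theory Probab. Appl.},
16(2), 1971.

\end{thebibliography}
}

\end{document}
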